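\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\D{\mathcal{E}}
\def\HH{\mathcal{H}}
\def\K{\mathcal{K}}
\def\tilde{\widetilde}
\def\eps{\varepsilon}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\arccosh}{arccosh}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}

\title{The additivity principle for the heat current in the
Kipnis--Marchioro--Presutti model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the exponential growth rate $k_\lambda$ of $\E\, e^{\lambda Q_t}$, where
$Q_t$ is the heat carried by the Kipnis--Marchioro--Presutti process between two
reservoirs of temperatures $T_a$ and $T_b$. We show that
\[
k_\lambda/\kappa\longrightarrow \arccos^2\sqrt{(1-\lambda T_a)(1+\lambda T_b)}
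\qquad\hbox{for all } \lambda\in(-1/T_b,1/T_a),
\]
where $\kappa$ is the effective conductance of the underlying network. This holds
along every sequence of uniformly elliptic networks of bounded degree in which the
largest voltage drop across an edge tends to $0$. For a chain, it is the formula
predicted by the additivity principle of Bodineau and Derrida. In higher dimension,
it establishes for this model the universality predicted by Akkermans, Bodineau,
Derrida and Shpielberg. We deduce a large deviation principle for the current, and
we show that the formula can fail for point contacts in dimension $3$. The proofs
start from a formula which couples a direct and an adjoint test function, analogous
to Nadin's characterization of the principal eigenvalue of a nonsymmetric operator.
\end{abstract}

\bigskip

\noindent {\bf Abbreviated title:} Additivity principle for the KMP model

\section{Introduction and main results}

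\subsection{General framework and hypotheses}

Consider a finite connected graph with vertex set $V\cup\{a,b\}$. The vertices $a$
and $b$ are not adjacent. They represent reservoirs of temperatures $T_a,T_b>0$.
Each edge $e$ has a conductance $c_e$, and we assume that for some $K\geq1$:
\begin{equation}\label{hyp}
K^{-1}\leq c_e\leq K \hbox{ for all } e,\qquad \deg (i)\leq K \hbox{ for all } i\in V.
\end{equation}
The degrees of $a$ and $b$ are arbitrary.

A state of the \textit{Kipnis--Marchioro--Presutti (KMP) process} is a family of
energies $z\in[0,\infty)^V$. The edges carry independent Poisson clocks of rates
$\rho_e$. At each ring we draw a new variable $U$, uniform in $[0,1]$. If the edge
contains a reservoir $p\in\{a,b\}$, we also draw an independent exponential variable
$X$ of mean $T_p$. There are three kinds of edges.
\begin{itemize}
\item An \textit{inner edge} $\{i,j\}\subset V$ has rate $\rho_e=2c_e$ and replaces
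$(z_i,z_j)$ by $(U(z_i+z_j),(1-U)(z_i+z_j))$.
\item An \textit{exchange edge} $\{i,p\}$ has rate $\rho_e=2c_e$ and replaces $z_i$
by $U(z_i+X)$.
\item A \textit{refresh edge} $\{i,p\}$ has rate $\rho_e=c_e$ and replaces $z_i$ by $X$.
\end{itemize}
Both boundary rules are in use, and each boundary edge may follow either of them.

Let $Q_t$ be the net energy received from $a$ up to time $t$. Its Laplace transform
is governed by the nonsymmetric operator
\begin{equation}\label{defL}
L_\lambda\phi=\sum_e\rho_e(M_e\phi-\phi),\qquad
M_e\phi(z)=\E\big[e^{\lambda \delta Q}\phi(z')\big],
\end{equation}
where $z'$ is the state after a ring of $e$ and $\delta Q$ is the increment of $Q$.
The role of the principal eigenvalue is played by the growth rate of
$\E_z e^{\lambda Q_t}$. We write $k_\lambda^-$ and $k_\lambda^+$ for the lower and
upper limits of $t^{-1}\ln \E_ze^{\lambda Q_t}$ as $t\to+\infty$.

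We orient the edges arbitrarily and set $\nabla_e f=f_j-f_i$ for $e=(i,j)$. We also
set, for $i\in V$,
\[
\begin{gathered}
\D(f,g)=\sum_ec_e\nabla_ef\,\nabla_eg,\qquad
\Delta f_i=\sum_{j\sim i}c_{ij}(f_j-f_i),\\
\Gamma(f)_i=\frac12\sum_{j\sim i}c_{ij}(f_j-f_i)^2 .
\end{gathered}
\]
Let $h$ solve $\Delta h=0$ in $V$, $h_a=0$, $h_b=1$. The \textit{effective
conductance} and the \textit{largest voltage drop} are
\[
\kappa=\D(h,h),\qquad \eps=\max_e|\nabla_eh|.
\]
A summation by parts gives
\begin{equation}\label{flux}
\D(h,f)=\kappa\,(f_b-f_a)\quad\hbox{for all } f.
\end{equation}

We are interested in networks for which $\eps$ is small. A chain of $N$ sites with
unit conductances has $\kappa=\eps=1/(N+1)$. A slab of $\mathbb{Z}^d$ of length $N$,
attached by two opposite faces, has the same $\eps$ whatever its cross section.
Taking $f=1_{\{h>s\}}$ in (\ref{flux}) shows that $\eps\leq K\kappa$, so that every
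network of large resistance is also covered.

\subsection{The link with nonequilibrium statistical mechanics}

C. Kipnis, C. Marchioro and E. Presutti \cite{KMP} introduced this process in 1982
and derived Fourier's law for it. In our notation, the mean current is
$\kappa(T_a-T_b)$. The process has since become a standard test case for theories of
fluctuations out of equilibrium.

In 2004, T. Bodineau and B. Derrida \cite{BD04} proposed an \textit{additivity
principle} which determines the whole distribution of the current in a diffusive
chain. It amounts to assuming that an atypical current is produced by a profile
which does not depend on time. For the KMP chain, it predicts that
$k_\lambda^\pm/\kappa$ converges to
\begin{equation}\label{AP}
\sup_{\tau}\Big(\frac{\lambda_*^2}{\int_0^1\tau^{-2}}
-\int_0^1\frac{\tau'^2}{4\tau^2}\Big),\qquad
\lambda_*=\lambda-\frac1{2T_a}+\frac1{2T_b},
\end{equation}
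where $\tau$ runs over the positive profiles with $\tau(0)=T_a$ and $\tau(1)=T_b$.
This prediction has a known closed form (see \cite{BD04,HG09,ILW}). For
$-1/T_b<\lambda<1/T_a$ and $\Omega=(1-\lambda T_a)(1+\lambda T_b)$, it reads
\begin{equation}\label{defF}
F(\lambda)=\left\{\begin{array}{ll}
\arccos^2\sqrt\Omega&\hbox{ if } 0<\Omega\leq1,\\
-\arccosh^2\sqrt\Omega&\hbox{ if } \Omega\geq1.
\end{array}\right.
\end{equation}
The second line is the analytic continuation of the first. E. Akkermans,
T. Bodineau, B. Derrida and O. Shpielberg \cite{ABDS} later argued that, for
diffusive systems in any dimension, the geometry should only enter through the
factor $\kappa$.

\bigskip

The assumption of a stationary profile was examined by L. Bertini, A. De Sole,
D. Gabrielli, G. Jona-Lasinio and C. Landim \cite{BDGJL,MFT} within macroscopic
fluctuation theory. They justified it under a condition which, for a constant
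diffusivity, says that the mobility is concave. This covers the symmetric exclusion
process. The mobility $\tau^2$ of the KMP model is convex, and on a ring the
assumption is in fact wrong: large currents are carried more cheaply by traveling
waves \cite{BDGJL,BD05,HG11}. Between reservoirs, the prediction is supported by the
simulations of P. Hurtado and P. Garrido \cite{HG09} and by the stability analysis of
O. Shpielberg and E. Akkermans \cite{SA}.

A second obstacle is the passage from the process to the macroscopic theory. It has
been carried out for exclusion processes (see \cite{BGLandim} and the references
there). For the KMP model, the equilibrium measure has only some exponential
moments, and the usual estimates break down \cite{BGL}. We know of no proof of
(\ref{defF}) for the KMP process, even for the chain and for small $\lambda$.

\subsection{The additivity principle and eigenvalue formulas}

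Our main result proves both predictions, in the whole range of $\lambda$.

\begin{thm}\label{main}
Let $K\geq1$, $T_a,T_b>0$, $\lambda\in(-1/T_b,1/T_a)$ and $\delta>0$. There exist
$\eps_0>0$ and $C$ such that, for every network satisfying (\ref{hyp}) and
$\eps\leq\eps_0$, every initial state $z$ and every $t\geq0$:
\[
\big|\ln\E_ze^{\lambda Q_t}-t\kappa F(\lambda)\big|
\leq\delta\, t\kappa+C|V|+|\lambda|\sum_{i\in V}z_i .
\]
In particular, $|k^\pm_\lambda/\kappa-F(\lambda)|\leq\delta$.
\end{thm}

\begin{cor}\label{LDP}
Consider a sequence of networks satisfying (\ref{hyp}) with the same $K$, together
with initial states $z$ and times $t$. Assume that $\eps\to0$ and
$(|V|+\sum_iz_i)/(t\kappa)\to0$. Then $Q_t/(t\kappa)$ satisfies a large deviation
principle with speed $t\kappa$ and rate function
\[
j\mapsto\sup_{-1/T_b<\lambda<1/T_a}\big(\lambda j-F(\lambda)\big).
\]
\end{cor}

For a chain or a slab of length $N$ with bounded initial energy per site, the
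condition on the time is $t\gg N^2$.

\bigskip

The problem has an analogue in G. Nadin's work \cite{Nadin} on periodic
elliptic operators. If $\phi$ and $\tilde\phi$ are the direct and adjoint principal
eigenfunctions, the variables
\begin{equation}\label{cdv}
\alpha=\sqrt{\phi\tilde\phi},\qquad \beta=\frac12\ln(\phi/\tilde\phi)
\end{equation}
turn the eigenvalue problem into a saddle point problem, and eliminating $\beta$
produces an effective conductivity. Nadin credits the variables (\ref{cdv}) to
S. Heinze, and the saddle point formula goes back to M. Donsker and S. Varadhan
\cite{DV} and C. J. Holland \cite{Holland}. In dimension $1$, the result of
\cite{Nadin} is that the top eigenvalue of $(d/dx+\lambda)^2+\mu$ on $1$-periodic
functions equals
\[
\max_{\alpha>0,\ \int_0^1\alpha^2=1}\Big(\frac{\lambda^2}{\int_0^1\alpha^{-2}}
-\int_0^1\alpha'^2+\int_0^1\mu\alpha^2\Big).
\]
This has the same structure as (\ref{AP}). The variables (\ref{cdv}) also make sense for the
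jump operator $L_\lambda$, with exponential functions $\phi$ and $\tilde\phi$. The
corresponding functional is explicit, and so is its saddle point when $\eps\to0$. From
this point we build a subsolution and a supersolution. No hydrodynamic limit is
needed, and no assumption is made on the optimal profile.

Three ideas are borrowed from other works. The action of the generator on exponentials leads,
without the tilt $\lambda$, to the averaging process studied by A. De Masi,
P. Ferrari and D. Gabrielli \cite{DFG}, see also \cite{GRT}. The reduction to the
single parameter $\Omega$ is a form of the $SU(1,1)$ symmetry of the model
\cite{GKRV}, and such reductions appear in \cite{DDR,DG,ILW}. Lastly, composing a
one-dimensional profile with $h$ is the device of \cite{ABDS}.

\subsection{Counterexample in higher dimension}

It is not enough for the network to be large. For the exclusion process, the
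computations of \cite{ABDS} showed a discrepancy on cubes, which was attributed to
the small size of the contacts. For the KMP model we have the following statement.

\begin{prop}\label{cex}
Let $V=\{1,\dots,N\}^d$ with nearest neighbor edges and unit conductances. Attach
$a$ and $b$ to two opposite corners, each by one edge.

1) If $d\leq2$, then $k_\lambda^\pm/\kappa\to F(\lambda)$ as $N\to+\infty$, for all
$\lambda\in(-1/T_b,1/T_a)$.

2) If $d\geq3$, there exist $T_a$, $T_b$ and $\lambda\in(-1/T_b,1/T_a)$ such that
$k_\lambda^-/\kappa\geq F(\lambda)+1$ for all $N$.
\end{prop}

Our proof bounds $k^-_\lambda/\kappa$ from below by $F(\lambda)-O(\eps)$. The error
in our upper bound decays much more slowly, and we do not know whether it is also
of order $\eps$.

\section{A characterization of the growth rate by test functions}

\subsection{Statement of the characterization}

The case $\lambda=0$ is trivial and we assume $\lambda\neq0$. Set
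\begin{equation}\label{data}
y_a=\lambda,\quad y_b=0,\quad r_a=\frac1{T_a}-\lambda,\quad r_b=\frac1{T_b}.
\end{equation}
More generally, we call $(y_a,y_b,r_a,r_b)$ \textit{admissible} if $y_a\neq y_b$ and
if $x+r_a$ and $x+r_b$ are positive on the segment $I$ with endpoints $y_a,y_b$. We
attach to such data the cross ratio
\[
\Omega=\frac{(y_b+r_a)(y_a+r_b)}{(y_a+r_a)(y_b+r_b)}.
\]
The data (\ref{data}) are admissible, and their cross ratio is the number $\Omega$
of (\ref{defF}).

A point $y\in I^V$ is always completed by the values $y_a$ and $y_b$. Let $y^{e,x}$
be obtained from $y$ by setting the coordinates in $e\cap V$ equal to $x$, and let
$\av$ denote the mean value over a segment. For $g\in\mathcal{C}^0(I^V)$ we define
\[
\K_eg(y)=\left\{\begin{array}{ll}
\displaystyle\av_{x\in[y_i,y_j]}g(y^{e,x})&\hbox{for an inner edge }\{i,j\},\\[3mm]
\displaystyle\av_{x\in[y_i,y_p]}\frac{y_p+r_p}{x+r_p}\,g(y^{e,x})
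&\hbox{for an exchange edge }\{i,p\},\\[3mm]
\displaystyle\frac{y_p+r_p}{y_i+r_p}\,g(y^{e,y_p})&\hbox{for a refresh edge }\{i,p\},
\end{array}\right.
\]
and
\[
\A g=\sum_e\rho_e(\K_eg-g),\qquad \HH[f]=e^{-f}\A e^f.
\]
The operator $\A$ is bounded. For each $y$, the map $f\mapsto\HH[f](y)$ is convex,
since up to a constant it is a positive mixture of the functions $e^{f(y')-f(y)}$.

\begin{prop}\label{dual}
1) For the data (\ref{data}),
\[
\big|\ln\E_ze^{\lambda Q_t}-\ln (e^{t\A}1)(0)\big|\leq|\lambda|\sum_iz_i .
\]
2) For all admissible data, all $f\in\mathcal{C}^0(I^V)$ and all $y\in I^V$,
\[
t\min\HH[f]-\osc f\leq\ln(e^{t\A}1)(y)\leq t\max\HH[f]+\osc f .
\]
\end{prop}

Next, let $\phi_y(z)=\exp(-\sum_{i\in V}y_iz_i)$. Take $r\in\R^V$ such that $x+r_i>0$
for all $x\in I$ and $i\in V$, and complete it by $r_a$ and $r_b$. We regard
$\phi=\phi_y$ as a direct test function and $\tilde\phi=\phi_r$ as an adjoint one,
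and we set
\[
f_r(y)=\ln\int\phi_r\phi_y\,dz=-\sum_{i\in V}\ln(y_i+r_i).
\]
The change of variables (\ref{cdv}) becomes
\[
\alpha^2=e^{-\sum_iz_i/\tau_i},\quad\beta=\sum_i\beta_iz_i,\qquad\hbox{where }\
\tau_i=\frac1{y_i+r_i},\quad\beta_i=\frac{r_i-y_i}2 .
\]
Thus $\alpha^2$ is a local equilibrium with temperatures $\tau_i$.

\begin{thm}\label{formula}
For the data (\ref{data}),
\[
\HH[f_r](y)=\frac{\int\phi_r\,L_\lambda\phi_y\,dz}{\int\phi_r\,\phi_y\,dz}.
\]
For all admissible data, with sums over the edges $e=(i,j)$,
\begin{equation}\label{saddle}
\HH[f_r](y)\geq-\sum_ec_e\tau_i\tau_j\nabla_ey\,\nabla_er
=\sum_ec_e\Big(\tau_i\tau_j(\nabla_e\beta)^2
-\frac{(\nabla_e\tau)^2}{4\tau_i\tau_j}\Big).
\end{equation}
If $r$ is constant on $V\cup\{a,b\}$, then $\HH[f_r]=0$.
\end{thm}

For the data (\ref{data}) we have $\beta_b-\beta_a=\lambda_*$. Minimizing the first
term on the right of (\ref{saddle}) over $\beta$ therefore gives $\lambda_*^2$ times
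the effective conductance of the weights $c_e\tau_i\tau_j$. This is the counterpart
of the effective diffusivity in \cite{Nadin}. On a chain it is a harmonic mean, and
we recognize a discrete form of (\ref{AP}).

\subsection{Proof of Proposition \ref{dual} and Theorem \ref{formula}}

\noindent{\bf Proof of Proposition \ref{dual}.} We first check that
\begin{equation}\label{intertw}
(M_e\phi_y)(z)=\big(\K_e\phi_\cdot(z)\big)(y)\quad\hbox{for all } y\in I^V.
\end{equation}
For an inner edge, $y_iz_i'+y_jz_j'=x(z_i+z_j)$ with $x=Uy_i+(1-U)y_j$. For a
boundary edge $\{i,p\}$, we have $\lambda\delta Q=y_p(z_i'-z_i)$. Hence
\[
\lambda\delta Q-y_iz_i'=\left\{\begin{array}{ll}
-xz_i-(x-y_p)X,\quad x=y_p+U(y_i-y_p),&\hbox{(exchange)}\\
-y_pz_i-(y_i-y_p)X.&\hbox{(refresh)}
\end{array}\right.
\]
As $\E\, e^{-(x-y_p)X}=(y_p+r_p)/(x+r_p)$ for $x\in I$, this proves (\ref{intertw}).

Conditionally on the sequence $e_1,\dots,e_m$ of the edges which ring before time
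$t$, the expectation of $e^{\lambda Q_t}$ is $M_{e_1}\cdots M_{e_m}\phi_0(z)$. By
(\ref{intertw}) and Tonelli's theorem, this equals
$(\K_{e_m}\cdots\K_{e_1}\phi_\cdot(z))(0)$. The law of the sequence is invariant under
reversal, so that $\E_ze^{\lambda Q_t}=(e^{t\A}\phi_\cdot(z))(0)$. The operator
$e^{t\A}$ preserves positivity and $|\ln\phi_y(z)|\leq|\lambda|\sum_iz_i$ on $I^V$.
This gives 1).

If $\A e^f\leq me^f$, then $t\mapsto e^{-mt}e^{t\A}e^f$ is nonincreasing, and thus
$e^{t\A}e^f\leq e^{mt}e^f$. This gives the upper bound in 2). The lower bound is
obtained in the same way. $\Box$

\bigskip

\noindent{\bf Proof of Theorem \ref{formula}.} The first identity follows by
integrating (\ref{intertw}) against $\phi_r$. For $e=(i,j)$, set
\[
Z_e=\frac{(y_j+r_i)(y_i+r_j)}{(y_i+r_i)(y_j+r_j)}
=1+\tau_i\tau_j\nabla_ey\,\nabla_er .
\]
For an inner or an exchange edge, a partial fraction decomposition gives
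\[
e^{-f_r}\K_ee^{f_r}=\av_{x\in[y_i,y_j]}\frac{(y_i+r_i)(y_j+r_j)}{(x+r_i)(x+r_j)}
=\frac{\ln Z_e}{Z_e-1}\geq1-\frac{Z_e-1}2,
\]
with the value $1$ if $Z_e=1$. For a refresh edge,
$e^{-f_r}\K_ee^{f_r}=1/Z_e\geq1-(Z_e-1)$. In all cases, the contribution of $e$ to
$\HH[f_r]$ is at least $c_e(1-Z_e)$, and it vanishes if $Z_e=1$. The equality in
(\ref{saddle}) comes from $y=\frac1{2\tau}-\beta$ and $r=\frac1{2\tau}+\beta$. $\Box$

\subsection{An equivalent problem and its saddle point}\label{normal}

\begin{prop}\label{moebius}
Let $\A$ and $\tilde\A$ be associated with two admissible data having the same cross
ratio. There exist a homeomorphism $\Phi:I\to\tilde I$ and a constant $C$, depending
only on these data, such that for all $t$ and $y$:
\[
\big|\ln(e^{t\A}1)(y)-\ln(e^{t\tilde\A}1)(\Phi y)\big|\leq C|V|,
\]
where $\Phi$ acts on each coordinate.
\end{prop}

\noindent{\bf Proof.} We parametrize both segments affinely by $s\in[0,1]$, with
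$s_a=0$ and $s_b=1$. The functions $\ell_p=(x+r_p)/(y_p+r_p)$ become
\[
\ell_a(s)=1-s+\Omega_as,\qquad \ell_b(s)=s+\Omega_b(1-s),
\]
where $\Omega_a,\Omega_b>0$ and $\Omega_a\Omega_b=\Omega$. Set
$m=\Omega_a/\tilde\Omega_a=\tilde\Omega_b/\Omega_b$, $D(s)=1-s+ms$ and
$\Phi(s)=ms/D(s)$. Then
\[
\frac{\Phi'(s)}{\Phi(s_j)-\Phi(s_i)}=\frac{D(s_i)D(s_j)}{D(s)^2(s_j-s_i)},\qquad
\tilde\ell_p(\Phi(s))=\frac{D(s_p)}{D(s)}\,\ell_p(s).
\]
Let $\mathcal{U}g(s)=g(\Phi s)\prod_{i\in V}D(s_i)^{-1}$. These two identities give
$\K_e\mathcal{U}=\mathcal{U}\tilde\K_e$ for the three kinds of edges. Hence
$e^{t\A}\mathcal{U}1=\mathcal{U}e^{t\tilde\A}1$. We conclude by positivity, since
$|\ln\mathcal{U}1|\leq|\ln m|\,|V|$. $\Box$

\bigskip

The continuous version of (\ref{saddle}) is $-\int_0^1Y'R'/(Y+R)^2$. For
$\Omega\neq1$ we use the following critical points of this functional, where
$\vartheta=\sqrt{|F(\lambda)|}$ and $s\in[0,1]$:
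\[
\begin{array}{lll}
Y=\tan\theta,\quad R=\cot\theta,&\theta(s)=\frac\pi4+\vartheta(s-\frac12),
&\hbox{if }\Omega<1,\\[1mm]
Y=R=e^{2\vartheta s},&&\hbox{if }\Omega>1.
\end{array}
\]
In the first case $\vartheta<\pi/2$, so that $Y$ and $R$ are always smooth and
positive. The data $(Y(0),Y(1),R(0),R(1))$ are admissible. Their cross ratio is
$\cos^2\vartheta$ in the first case and $\cosh^2\vartheta$ in the second, that is,
$\Omega$. With $\tau^*=1/(Y+R)$ and $F=F(\lambda)$, a direct computation gives
\begin{equation}\label{EL}
R''=2\tau^*R'^2,\qquad -(\tau^*)^2\,Y'R'=F.
\end{equation}
We also set
\[
\gamma=\frac Y{Y+R},\qquad w=\gamma(1-\gamma),\qquad \Psi(s)=\gamma(s)+\sigma s,
\]
with $\sigma=0$ if $\Omega<1$ and $\sigma=\vartheta$ if $\Omega>1$. Thus
$\gamma=\sin^2\theta$ in the first case and $\gamma=1/2$ in the second. In both
cases $\min w>0$ and
\begin{equation}\label{calib}
\Psi'^2=4\vartheta^2w,\qquad \vartheta^2-\sigma\ln\frac{Y(1)}{Y(0)}=F.
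\end{equation}

\section{Construction of the test functions}

In this section $\Omega\neq1$, and $\A$ is associated with the data
$(Y(0),Y(1),R(0),R(1))$. Then $I$ is a compact subset of $(0,+\infty)$, and we set
\[
\xi_i=\ln y_i,\qquad\eta_e=\nabla_e\xi,\qquad S=\D(\xi,\xi).
\]
The constants $C$, $c_0>0$ and those in $O(\cdot)$ depend only on $K$ and $\Omega$. A
smooth function $G$ on $[0,1]$ is identified with the function $G_i=G(h_i)$ on the
vertices. Since $\Delta h=0$, Taylor's formula gives
\begin{equation}\label{chain}
\Delta G_i=\big(G''(h_i)+O(\eps)\big)\Gamma(h)_i\quad\hbox{for } i\in V.
\end{equation}
Note also that $\sum_{i\in V}\Gamma(h)_i\leq\kappa$ and $\Gamma(h)_i\leq C\eps^2$.

\subsection{The lower bound}

We fix the adjoint function at the saddle point and let the direct function vary.

\begin{prop}\label{lower}
Let $f_1=f_r$ with $r_i=R(h_i)$. Then
$\HH[f_1]\geq F\kappa-C\eps(\kappa+S)$ on $I^V$.
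\end{prop}

\noindent{\bf Proof.} As $\nabla_ey=-\nabla_e\tau/(\tau_i\tau_j)-\nabla_eR$,
inequality (\ref{saddle}) reads
\[
\HH[f_1]\geq\D(R,\tau)+\sum_ec_e\tau_i\tau_j(\nabla_eR)^2 .
\]
Write $\tau=\tau^*+d$. The function $d$ is bounded, vanishes at $a$ and $b$, and
satisfies $|\nabla_ed|\leq C(|\eta_e|+|\nabla_eh|)$. We expand the right-hand side in
powers of $d$. By (\ref{EL}), the term of order $0$ is
\[
-\sum_ec_e\tau^*_i\tau_j^*\nabla_eY\,\nabla_eR=F\kappa+O(\eps\kappa).
\]
By a summation by parts, (\ref{chain}) and (\ref{EL}), the term of order $1$ is
\[
\sum_{i\in V}d_i\big((-R''+2\tau^*R'^2)(h_i)+O(\eps)\big)\Gamma(h)_i=O(\eps\kappa).
\]
Since $d_id_j\geq-(\nabla_ed)^2/4$, the term of order $2$ is at least
$-C\eps^2(\kappa+S)$. $\Box$

\subsection{A first upper bound}

We now let the adjoint function respond to the direct one. Up to an additive
constant, the maximum over $r$ of $f_r(y)+\sum_i(1-\gamma_i)\ln r_i$ is
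\[
f_0(y)=-\sum_{i\in V}\gamma_i\xi_i .
\]
The weights $\gamma_i$ are chosen so that the maximizer is $r=R$ when $y=Y$. Let
$H_e$ be the contribution of the edge $e$ to $\HH[f_0]$.

\begin{prop}\label{rough}
If $\eps$ is small enough, then every edge satisfies
\begin{equation}\label{alledges}
H_e\leq c_e\big(\eta_e\nabla_e\gamma-2c_0\eta_e^2\big),
\end{equation}
and every inner edge $e=(i,j)$ satisfies
\begin{equation}\label{inner}
H_e\leq c_e\Big(\eta_e\nabla_e\gamma-\frac{w_i}3\eta_e^2
+C(\eps+\eta_e^2)\eta_e^2\Big).
\end{equation}
Consequently, $\HH[f_0]\leq C\kappa-c_0S$.
\end{prop}

\noindent{\bf Proof.} Write $\eta=\eta_e$ and $\nu=1-\gamma_i-\gamma_j$. For an inner
edge,
\begin{equation}\label{sinh}
e^{-f_0}\K_ee^{f_0}=y_i^{\gamma_i}y_j^{\gamma_j}\av_{x\in[y_i,y_j]}x^{\nu-1}
=e^{\eta\nabla_e\gamma/2}\,\frac{\sinh(\nu\eta/2)}{\nu\sinh(\eta/2)},
\end{equation}
the last quotient being extended by continuity. Here $\eta$ is bounded, $|\nu|$ stays
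away from $1$, and $1-\nu^2=4w_i+O(\eps)$. The power series of $\sinh$ shows that the
quotient equals $1-(1-\nu^2)\eta^2/24+O(\eta^4)$ and is at most $1-\eta^2/C$. As
$\nabla_e\gamma=O(\eps)$ and $\rho_e=2c_e$, we obtain (\ref{alledges}) and
(\ref{inner}).

For a reservoir $p$ and $x\in I$, the strict convexity of the exponential gives
\[
\frac{x+r_p}{y_p+r_p}=\gamma_p\frac x{y_p}+1-\gamma_p
\geq\Big(\frac x{y_p}\Big)^{\gamma_p}\Big(1+\frac1C\ln^2\frac x{y_p}\Big).
\]
Thus $e^{-f_0}\K_ee^{f_0}$ is bounded by the right-hand side of (\ref{sinh}) for an
exchange edge. It is bounded by $e^{\eta\nabla_e\gamma}/(1+\eta^2/C)$ for a refresh
edge, whose rate is $c_e$. This gives (\ref{alledges}) for the boundary edges. The
last assertion follows from $\D(\gamma,\xi)\leq C\sqrt{\kappa S}$. $\Box$

\subsection{Correction of the upper bound}

Maximizing (\ref{inner}) edge by edge misses the constant $F$ by a factor $3$. The
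reason is that this allows smooth configurations $\xi$, whereas the dynamics makes
them rough at small scales. We recover this factor by adding a corrector to $f_0$,
in the spirit of the perturbed test function method of L. C. Evans \cite{Evans}. The
corrector is a local variance of $\xi$, which is switched off where $\xi$ oscillates
too much.

\begin{prop}\label{upper}
For all $\delta>0$, there exists $\eps_0=\eps_0(\delta,K,\Omega)>0$ with the following
property. If $\eps\leq\eps_0$, there is $q\in\mathcal{C}^0(I^V)$ such that
$|q|\leq|V|$ and
\[
\HH[f_0+q]\leq F\kappa+\delta(\kappa+S)\quad\hbox{on } I^V.
\]
\end{prop}

\noindent{\bf Proof.} Fix an integer $n\geq1$. Constants $C_n$ may also depend on
$n$. The notation $o(1)$ refers to $\eps\to0$ with $n$ fixed, uniformly with respect
to the network and to $y$.

\smallskip

{\bf A smoothing operator.} Set $\Delta f_a=\Delta f_b=0$ and
$P=(\mathrm{Id}+\Delta/(2K^2))^n$. This is a Markov kernel which commutes with
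$\Delta$ and is symmetric on $V\times V$. We claim that
\begin{equation}\label{heat}
P_{ik}\leq2Kn^{-1/3}\quad\hbox{for all } i,k\in V.
\end{equation}
Indeed, let $f_k=P_{ik}$ on $V$ and $f_a=f_b=0$. With Dirichlet conditions, the
spectrum of $-\Delta$ lies in $[0,2K^2]$. Hence
$\D(f,f)\leq2K^2\max_{[0,1]}(1-x)x^{2n}\leq K^2/n$. Let $M=\max f$, and follow a
simple path from a maximum point to a reservoir. As $\sum_kf_k\leq1$, we meet a
vertex where $f\leq M/2$ within $2/M$ steps. The Cauchy--Schwarz inequality gives
$\D(f,f)\geq M^3/(8K)$, and (\ref{heat}) follows.

For $i\in V$, let $B_m(i)$ be the set of the endpoints of the paths which start from
$i$, have at most $m$ edges, and stay in $V$ except possibly at their last vertex.
Define
\[
\bar\xi=P\xi,\qquad v=P(\xi^2)-\bar\xi^{\,2},\qquad
u_i=\big(\osc_{B_{n+1}(i)}\xi\big)^2,\qquad
u_i^+=\big(\osc_{B_{n+2}(i)}\xi\big)^2 .
\]
Hypothesis (\ref{hyp}) gives
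\begin{equation}\label{local}
\sum_{i\in V}u_i\leq\sum_{i\in V}u_i^+\leq C_nS .
\end{equation}
The measure $P_{i\cdot}$ is supported in $B_n(i)$. Hence
$(\xi_i-\bar\xi_i)^2\leq u_i$, and $(\nabla_e\bar\xi)^2\leq u_i$ if $i\in e$.
Moreover, $0\leq v_i\leq\min(u_i,u_j)$ for every neighbor $j\in V$ of $i$.

\smallskip

{\bf Definition of the corrector.} Let $\chi(s)$ be equal to $1$ for $s\leq\eps$, to
$0$ for $s\geq\sqrt\eps$, and affine in $\ln s$ in between. Then
\begin{equation}\label{slow}
\min(s,s')\,|\chi(s)-\chi(s')|\leq\frac{2|s-s'|}{|\ln\eps|}
\quad\hbox{for all } s,s'\geq0 .
\end{equation}
Let $\zeta(s)$ be equal to $0$ if $\min(s,1-s)\leq\sqrt\eps$, to $1$ if
$\min(s,1-s)\geq2\sqrt\eps$, and affine on the two remaining intervals. We set
\[
g_i=w_i\,\zeta(h_i)\,\chi(u_i),\qquad g_a=g_b=0,\qquad
q=-\frac12\sum_{i\in V}g_iv_i .
\]
Since $\chi(u_i)v_i\leq\sqrt\eps$, we have $|q|\leq|V|$. For small $\eps$, the
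condition $\zeta(h_i)\neq0$ forces $B_{n+2}(i)\subset V$. Thus the boundary edges do
not modify $q$.

\smallskip

{\bf Linearization.} An \textit{update} of an inner edge $e=(k,l)$ replaces $\xi_k$
and $\xi_l$ by a common value $x$ lying between them. Let $\A_0$ be the generator
which updates each inner edge at rate $2c_e$, with $x$ uniformly distributed. In
this step, primes denote values after an update. The new values of $\xi$ on $B_m(i)$
lie in the convex hull of the old values on $B_{m+1}(i)$. Therefore
\begin{equation}\label{after}
v_i'\leq\min(u_i,u_i'),\qquad u_i'\leq u_i^+ .
\end{equation}
The pair $(u_i,v_i)$ can only change if $e$ meets $B_{n+1}(i)$. This happens for at
most $C_n$ vertices $i$ when $e$ is given, and for at most $C_n$ inner edges when $i$
is given. If $m_e$ is the sum of $u_i^+$ over these vertices, we get
\[
|q'-q|\leq C_n\min(\sqrt\eps,m_e),\qquad \sum_em_e\leq C_nS .
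\]
On the other hand,
\[
e^{-f_0-q}\K_ee^{f_0+q}=\av_{x\in[\xi_k,\xi_l]}\omega_e(x)\,e^{q'-q},
\]
where
\[
\omega_e(x)=\frac{\eta_e\,e^x}{e^{\xi_l}-e^{\xi_k}}\,
e^{\gamma_k(\xi_k-x)+\gamma_l(\xi_l-x)}=1+O(|\eta_e|).
\]
The integrand equals $\omega_e+(q'-q)$, up to an error bounded by
\[
C\big(|\eta_e||q'-q|+|q'-q|^2\big)\leq C_n\eps^{1/4}(\eta_e^2+m_e).
\]
Summing over $e$, we find $\HH[f_0+q]=\HH[f_0]+\A_0q+o(1)S$. Next,
\[
\chi(u_i')v_i'-\chi(u_i)v_i=\chi(u_i)(v_i'-v_i)+v_i'\big(\chi(u_i')-\chi(u_i)\big).
\]
By (\ref{slow}) and (\ref{after}), the last term is at most $2u_i^+/|\ln\eps|$ in
absolute value. With (\ref{local}), this yields
\begin{equation}\label{lin}
\HH[f_0+q]=\HH[f_0]-\frac12\sum_{i\in V}g_i\,\A_0v_i+o(1)S .
\end{equation}

\smallskip

{\bf Evolution of the local variance.} If $x$ is uniform between $\xi_k$ and $\xi_l$,
then $\E x^2=(\xi_k^2+\xi_l^2)/2-\eta_e^2/6$. Thus, at a vertex $k$ which has only
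inner edges,
\[
\A_0\xi_k=\Delta\xi_k,\qquad
\A_0(\xi_k^2)=\Delta(\xi^2)_k-\frac23\Gamma(\xi)_k .
\]
Assume that $g_i\neq0$. Then $\A_0(\bar\xi_i^{\,2})=2\bar\xi_i\Delta\bar\xi_i+N_i$,
where
\[
N_i=\sum_{e\ \rm inner}2c_e\,\E(\bar\xi_i'-\bar\xi_i)^2
\leq\sum_{e=(k,l)\ \rm inner}2c_e(P_{ik}+P_{il})^2\eta_e^2
\]
and $\bar\xi_i'$ is the value after an update of $e$. Since
$\Delta(\bar\xi^{\,2})=2\bar\xi\Delta\bar\xi+2\Gamma(\bar\xi)$ and $P\Delta=\Delta P$,
we obtain
\begin{equation}\label{var}
-\frac12\A_0v_i=-\frac12\Delta v_i+\frac13\big(P\Gamma(\xi)\big)_i
-\Gamma(\bar\xi)_i+\frac12N_i .
\end{equation}
We multiply by $g_i$, sum over $i$, and estimate three of the four terms.

First, $\sum_ig_i\Delta v_i=-\D(g,v)$, and only inner edges contribute to this sum.
On such an edge $e=(i,j)$, we have $|\nabla_ev|\leq\min(u_i,u_j)$ and
$|\nabla_eg|\leq C\sqrt\eps+|\chi(u_i)-\chi(u_j)|$. By (\ref{slow}) and
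(\ref{local}), $\D(g,v)=o(1)S$.

Second, (\ref{heat}) and $\sum_{i\in V}P_{ik}\leq1$ give
$\sum_ig_iN_i\leq Cn^{-1/3}S$, with $C$ independent of $n$.

Third, the symmetry of $P$ gives
\[
\frac13\sum_ig_i\big(P\Gamma(\xi)\big)_i
=\sum_{e=(k,l)}c_e\,\frac{(Pg)_k+(Pg)_l}6\,\eta_e^2 .
\]
The fraction is at most $w_k/3+C_n\eps$. It vanishes unless $e\subset B_{n+1}(i)$
for some $i$ with $g_i\neq0$. In that case $e$ is an inner edge with
$\eta_e^2\leq\sqrt\eps$, and we apply (\ref{inner}). To all the other edges we apply
(\ref{alledges}). It follows that
\[
\HH[f_0]+\frac13\sum_ig_i\big(P\Gamma(\xi)\big)_i\leq\D(\gamma,\xi)+o(1)S .
\]
Inserting these three estimates in (\ref{lin}) and (\ref{var}), we arrive at
\begin{equation}\label{almost}
\HH[f_0+q]\leq\D(\gamma,\xi)-\sum_{i\in V}g_i\Gamma(\bar\xi)_i
+\big(Cn^{-1/3}+o(1)\big)S .
\end{equation}

\smallskip

{\bf Completion of the square.} By (\ref{flux}),
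\begin{equation}\label{split}
\D(\gamma,\xi)=\D(\Psi,\bar\xi)+\D(\Psi,\xi-\bar\xi)
-\sigma\kappa\ln\frac{Y(1)}{Y(0)} .
\end{equation}
The function $\xi-\bar\xi$ vanishes at $a$ and $b$. A summation by parts,
(\ref{chain}) and (\ref{local}) give
\[
|\D(\Psi,\xi-\bar\xi)|\leq C\sum_{i\in V}\Gamma(h)_i\sqrt{u_i}
\leq C_n\eps\sqrt{\kappa S}.
\]
It remains to bound
\begin{equation}\label{square}
\D(\Psi,\bar\xi)-\sum_{i\in V}g_i\Gamma(\bar\xi)_i
=\sum_{e=(i,j)}c_e\Big(\nabla_e\Psi\,\nabla_e\bar\xi
-\frac{g_i+g_j}2(\nabla_e\bar\xi)^2\Big).
\end{equation}
Call an edge \textit{good} if it is inner and if $\zeta(h)=\chi(u)=1$ at both of its
ends. By (\ref{calib}), the term of a good edge is at most
\[
\frac{c_e(\nabla_e\Psi)^2}{2(w_i+w_j)}\leq(\vartheta^2+C\eps)\,c_e(\nabla_eh)^2 .
\]
Thus the good edges contribute at most $(\vartheta^2+C\eps)\kappa$.

The other edges are of two types. For the first type, $h\leq3\sqrt\eps$ at both ends
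or $h\geq1-3\sqrt\eps$ at both ends. Applying (\ref{flux}) to $\min(h,3\sqrt\eps)$
and to $\max(h,1-3\sqrt\eps)$, we see that the sum of $c_e(\nabla_eh)^2$ over these
edges is at most $6\sqrt\eps\,\kappa$. For the second type, one end $i\in V$ satisfies
$u_i>\eps$. By (\ref{local}) there are at most $C_nS/\eps$ such vertices, and the
corresponding sum is at most $C_n\eps S$. As $\D(\bar\xi,\bar\xi)\leq C_nS$, the edges
which are not good contribute to (\ref{square}) at most
\[
C_n\big(\sqrt\eps\,\kappa+\eps S\big)^{1/2}S^{1/2}=o(1)(\kappa+S).
\]
Together with (\ref{almost}), (\ref{split}) and the second identity in
(\ref{calib}), this proves
\[
\HH[f_0+q]\leq F\kappa+\big(Cn^{-1/3}+o(1)\big)(\kappa+S).
\]
We choose $n$ such that $Cn^{-1/3}\leq\delta/2$, and then $\eps_0$ small enough.
$\Box$

\section{Proof of Theorem \ref{main} and construction of the counterexample}

\noindent{\bf Proof of Theorem \ref{main}.} If $\Omega=1$ and $\lambda\neq0$, then
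$r_a=r_b$ in (\ref{data}). Taking $r$ constant in Theorem \ref{formula} gives
$\HH[f_r]=0=F(\lambda)$, and we conclude by Proposition \ref{dual}.

Assume that $\Omega\neq1$. By Propositions \ref{dual} and \ref{moebius}, it is enough
to find, for the data of Section \ref{normal}, two functions $f^\pm$ such that
\begin{equation}\label{goal}
|f^\pm|\leq C|V|,\qquad \HH[f^+]\leq(F+C\delta)\kappa,\qquad
\HH[f^-]\geq(F-C\delta)\kappa,
\end{equation}
with $C$ independent of $\delta$. We may assume that $s=2\delta/c_0\leq1$. For small
$\eps$, Propositions \ref{lower}, \ref{rough} and \ref{upper} give
\[
\begin{gathered}
\HH[f_1]\geq F\kappa-\delta(\kappa+S),\qquad \HH[f_0]\leq C\kappa-c_0S,\\
\HH[f_0+q]\leq F\kappa+\delta(\kappa+S).
\end{gathered}
\]
Set $f^+=(1-s)(f_0+q)+sf_0$ and $f^-=(1+s)f_1-sf_0$. The convexity of $\HH$ yields
\[
\begin{array}{l}
\HH[f^+]\leq(1-s)\HH[f_0+q]+s\HH[f_0]\leq(F+C\delta)\kappa+(\delta-sc_0)S,\\[1mm]
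\HH[f^-]\geq(1+s)\HH[f_1]-s\HH[f_0]\geq(F-C\delta)\kappa+(sc_0-2\delta)S .
\end{array}
\]
As $sc_0=2\delta$, this proves (\ref{goal}). $\Box$

\bigskip

\noindent{\bf Proof of Corollary \ref{LDP}.} By Theorem \ref{main},
$(t\kappa)^{-1}\ln\E_ze^{\lambda Q_t}\to F(\lambda)$ on the interval
$(-1/T_b,1/T_a)$, which contains $0$. The function $F$ is smooth there, and it is
convex as a limit of convex functions. At both ends of the interval, $\Omega$ has a
simple zero, while $dF/d\Omega\to-\infty$. Hence $F'$ maps the interval onto $\R$.
The G\"artner--Ellis argument \cite[Theorem 2.3.6]{DZ} then applies and only uses
values of $\lambda$ in this interval. The upper bound follows from Chebyshev's
inequality, and the lower bound near $j=F'(\lambda)$ from tilting by
$e^{\lambda Q_t}$. $\Box$

\bigskip

\noindent{\bf Proof of Proposition \ref{cex}.} We use a classical fact (see
\cite[Chapter 2]{LP}). As $N\to+\infty$, the effective resistance between opposite
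corners of $\{1,\dots,N\}^d$ tends to infinity if $d\leq2$, and it stays bounded if
$d\geq3$.

If $d\leq2$, then $\eps\leq K\kappa\to0$ and Theorem \ref{main} applies.

If $d\geq3$, then $\kappa\geq\kappa_0$ for some $\kappa_0>0$ independent of $N$. With
probability at least $e^{-2t}$, the only edge containing $a$ does not ring before
time $t$, and then $Q_t=0$. Thus $k^-_\lambda/\kappa\geq-2/\kappa_0$ for all
$\lambda$. On the other hand, $\lambda=\frac12(1/T_a-1/T_b)$ gives
$\Omega=(T_a+T_b)^2/(4T_aT_b)$. Hence $F(\lambda)\leq-2/\kappa_0-1$ when $T_a/T_b$ is
large enough. $\Box$

\begin{thebibliography}{99}

\bibitem{ABDS} E. Akkermans, T. Bodineau, B. Derrida and O. Shpielberg. Universal
current fluctuations in the symmetric exclusion process and other diffusive systems.
{\em Europhys. Lett.}, 103:20001, 2013.

\bibitem{BDGJL} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim.
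Non equilibrium current fluctuations in stochastic lattice gases.
{\em J. Stat. Phys.}, 123:237--276, 2006.

\bibitem{MFT} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim.
Macroscopic fluctuation theory. {\em Rev. Mod. Phys.}, 87:593--636, 2015.

\bibitem{BGLandim} L. Bertini, D. Gabrielli and C. Landim. Concurrent
Donsker--Varadhan and hydrodynamical large deviations. {\em Ann. Probab.}, 51, 2023.

\bibitem{BGL} L. Bertini, D. Gabrielli and J. L. Lebowitz. Large deviations for a
stochastic model of heat flow. {\em J. Stat. Phys.}, 121:843--885, 2005.

\bibitem{BD04} T. Bodineau and B. Derrida. Current fluctuations in nonequilibrium
diffusive systems: an additivity principle. {\em Phys. Rev. Lett.}, 92:180601, 2004.

\bibitem{BD05} T. Bodineau and B. Derrida. Distribution of current in nonequilibrium
diffusive systems and phase transitions. {\em Phys. Rev. E}, 72:066110, 2005.

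\bibitem{DFG} A. De Masi, P. A. Ferrari and D. Gabrielli. Hidden temperature in the
KMP model. {\em J. Stat. Phys.}, 191, 2024.

\bibitem{DZ} A. Dembo and O. Zeitouni. {\em Large Deviations Techniques and
Applications}. Springer, second edition, 1998.

\bibitem{DDR} B. Derrida, B. Dou\c{c}ot and P.-E. Roche. Current fluctuations in the
one-dimensional symmetric exclusion process with open boundaries.
{\em J. Stat. Phys.}, 115:717--748, 2004.

\bibitem{DG} B. Derrida and A. Gerschenfeld. Current fluctuations in one dimensional
diffusive systems with a step initial density profile.
{\em J. Stat. Phys.}, 137:978--1000, 2009.

\bibitem{DV} M. D. Donsker and S. R. S. Varadhan. On a variational formula for the
principal eigenvalue for operators with maximum principle.
{\em Proc. Nat. Acad. Sci. U.S.A.}, 72:780--783, 1975.

\bibitem{Evans} L. C. Evans. The perturbed test function method for viscosity
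solutions of nonlinear PDE. {\em Proc. Roy. Soc. Edinburgh Sect. A}, 111:359--375, 1989.

\bibitem{GKRV} C. Giardin\`a, J. Kurchan, F. Redig and K. Vafayi. Duality and hidden
symmetries in interacting particle systems. {\em J. Stat. Phys.}, 135:25--55, 2009.

\bibitem{GRT} C. Giardin\`a, F. Redig and B. van Tol. Intertwining and propagation of
mixtures for generalized KMP models and harmonic models. {\em J. Stat. Phys.}, 192, 2025.

\bibitem{Holland} C. J. Holland. A minimum principle for the principal eigenvalue for
second-order linear elliptic equations with natural boundary conditions.
{\em Comm. Pure Appl. Math.}, 31:509--519, 1978.

\bibitem{HG09} P. I. Hurtado and P. L. Garrido. Test of the additivity principle for
current fluctuations in a model of heat conduction.
{\em Phys. Rev. Lett.}, 102:250601, 2009.

\bibitem{HG11} P. I. Hurtado and P. L. Garrido. Spontaneous symmetry breaking at the
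fluctuating level. {\em Phys. Rev. Lett.}, 107:180601, 2011.

\bibitem{ILW} A. Imparato, V. Lecomte and F. van Wijland. Equilibriumlike fluctuations
in some boundary-driven open diffusive systems. {\em Phys. Rev. E}, 80:011131, 2009.

\bibitem{KMP} C. Kipnis, C. Marchioro and E. Presutti. Heat flow in an exactly
solvable model. {\em J. Stat. Phys.}, 27:65--74, 1982.

\bibitem{LP} R. Lyons and Y. Peres. {\em Probability on Trees and Networks}.
Cambridge University Press, 2016.

\bibitem{Nadin} G. Nadin. The effect of the Schwarz rearrangement on the periodic
principal eigenvalue of a nonsymmetric operator.
{\em SIAM J. Math. Anal.}, 41:2388--2406, 2010.

\bibitem{SA} O. Shpielberg and E. Akkermans. Le Chatelier principle for
out-of-equilibrium and boundary-driven systems: application to dynamical phase
transitions. {\em Phys. Rev. Lett.}, 116:240603, 2016.

\end{thebibliography}

\end{document}
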